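# Poisson statistics and eigenvector localization in the bulk of heavy-tailed sample correlation matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf R$ be the sample correlation matrix of $n$ observations of a $p$-dimensional vector with iid symmetric components of tail index $\alpha$, and let $p/n\to\gamma\in(0,\infty)$. For $\alpha<1$ and a class of laws containing the Student and stable distributions, we prove that a positive fraction of the spectrum of $\mathbf R$ is Anderson localized. Above a fixed level $E_0$, the eigenvalues on the scale $1/p$ converge to a Poisson process, in measure with respect to the reference point. All but $o(p)$ of the corresponding eigenvectors are concentrated on boundedly many coordinates. For every $\alpha\in(0,2)$ we also show that the limiting spectral distribution has a continuous, strictly positive density on $(0,\infty)$. This answers the questions of Dong, Heiny and Yao on its support and absolute continuity.

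*MSC:* Primary 60B20; secondary 60G55, 82B44.
*Keywords:* Sample correlation matrix, heavy tails, Poisson statistics, localization, fractional moments.

## 1. Introduction

The spectrum of a sample correlation matrix is usually judged against its behavior for independent variables. For light-tailed data this benchmark consists of the Marčenko–Pastur law, eigenvalues that repel each other, and principal components spread over all coordinates. Standardization removes the scale of each variable, so one might hope that the last two features survive heavy tails. We show that both fail for a positive fraction of the spectrum when the data have tail index below one.

### 1.1 Model and assumptions

Let $\mathbf X=(X_{jt})$ be a $p\times n$ matrix with iid entries, and let $p/n\to\gamma\in(0,\infty)$. Dividing each row by its Euclidean norm gives a matrix $\mathbf Y$, and $\mathbf R=\mathbf Y\mathbf Y^\top$. We write $\lambda_1,\dots,\lambda_p$ for the eigenvalues of $\mathbf R$ and $u_1,\dots,u_p$ for orthonormal eigenvectors. We work under the following condition.

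**(A)** $X_{11}=V\zeta$, where $\zeta$ is standard normal and $V>0$ is independent of $\zeta$. Moreover, $\mathbb E V^{-1}<\infty$ and $\mathbb P(V>y)\sim cy^{-\alpha}$ as $y\to\infty$, for some $c>0$.

The $t$-distribution with $\alpha$ degrees of freedom and the symmetric $\alpha$-stable law both satisfy (A).

### 1.2 Background

Heiny and Yao [11] proved the following for symmetric regularly varying entries of index $\alpha\in(0,2)$. The empirical spectral distribution of $\mathbf R$ converges weakly in probability to a law $H_{\alpha,\gamma}$ that depends only on $\alpha$ and $\gamma$, the $\alpha$-heavy Marčenko–Pastur law. Dong, Heiny and Yao [9] showed that it has no atom in $(0,\infty)$. They list its support and its absolute continuity as open questions.

Fluctuations of $\mathbf R$ under heavy tails have been studied for global statistics and at the spectral edges. Li, Pan, Xie and Zhou [14] characterized when the universal CLT for linear spectral statistics holds. Heiny, Hu and Seo [10] found a transition from Gaussian to Poisson type limits for $\operatorname{tr}(\mathbf R^2)$, which for $\alpha<2$ occurs at $p\asymp n^{1/2}$. Extreme eigenvalues under finite variance are treated in [13, 15]. As in the earlier results [4, 18] for matrices with independent entries, the Poisson limits in [10, 13] are generated by a few exceptionally large entries. They do not describe the bulk of the spectrum.

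For Wigner matrices with $\alpha$-stable entries (Lévy matrices), Cizeau and Bouchaud [8] and Tarquini, Biroli and Tarzia [19] predicted localization and Poisson statistics at large energies when $\alpha<1$. Bordenave and Guionnet [6] proved a weak form of localization for $\alpha<2/3$. Aggarwal, Lopatto and Yau [2] proved GOE statistics in parts of the delocalized regime. Aggarwal, Bordenave and Lopatto [1] established a mobility edge through the limiting operator on a tree. These works rely on the independence of the entries, which $\mathbf Y$ does not have.

### 1.3 Contributions

- We prove Poisson statistics for bulk eigenvalues of $\mathbf R$, for every $\alpha\in(0,1)$ and every $\gamma$.
- We prove complete localization of the corresponding principal components.
- We prove a fractional moment bound for the resolvent down to the scale $n^{\delta-1}$, for a small $\delta>0$. Its proof deals with a resonance created by the standardization itself.
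- For every $\alpha\in(0,2)$ we determine the support of $H_{\alpha,\gamma}$ and show that it has a continuous positive density on $(0,\infty)$.

### 1.4 Outline of main results

Let $\rho$ denote the density of $H_{\alpha,\gamma}$. For $\alpha<1$ and $E>E_0$, our main result reads
$$\Xi_{n,E}:=\sum_{k=1}^p\delta_{p(\lambda_k-E)}\ \xrightarrow{\ \rm d\ }\ \text{Poisson process of intensity }\rho(E),$$
where the convergence holds in Lebesgue measure with respect to $E$.

We use the fractional moment method of Aizenman and Molchanov [3]. The idea of weighting fractional moments by a power of a diagonal resolvent entry is taken from [1]. The new difficulty is that the columns of $\mathbf Y$ are dependent, so only rows can be removed. A row dominated by one entry is close to a coordinate vector $e_t$. It adds almost exactly $1$ to a diagonal entry of $\mathbf Y^\top\mathbf Y$, and so provides almost no smoothing. We control such rows by a finite ladder of weights that are singular at these integer shifts.

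Poisson statistics are commonly deduced from localization by Minami's estimate [16]. Instead, we verify an approximate form of the Mecke equation [12, Chapter 4] by inserting one row.

### 1.5 Structure of the paper

Section 2 collects resolvent identities, estimates for quadratic forms and the key one-row inequality. The results are stated in Section 3 and discussed in Section 4. Section 5 proves the main theorems, and Section 6 proves the lemmas of Section 2.

### 1.6 Notation

We write $a\lesssim b$ if $a\le Cb$ for large $n$, with $C$ independent of $n$. We put $\beta=\alpha/2$ and $\|f\|_\sigma^\sigma=\sum_t|f_t|^\sigma$. The relation $D\succeq0$ means that $D$ is real and positive semidefinite. The resolvent of a real symmetric matrix is complex symmetric, and $\operatorname{Im}G$ is taken entrywise. Powers of complex numbers use the principal branch.

## 2. Preliminaries

### 2.1 Removing one row

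We rescale $\mathbf X$, which leaves $\mathbf R$ unchanged, so that its rows $x_j$ have entries $x_{jt}=v_{jt}\zeta_{jt}$ with $n\mathbb P(|x_{jt}|>y)\to y^{-\alpha}$. Then
$$n\,\mathbb P(v_{jt}>y)\lesssim y^{-\alpha},\qquad y>0.\tag{2.1}$$
Put $y_j=x_j/\|x_j\|$. The $n\times n$ matrix $B=\mathbf Y^\top\mathbf Y=\sum_jy_jy_j^\top$ has the same nonzero eigenvalues as $\mathbf R$. For $z=E+i\eta$ with $\eta>0$, let $G=(B-z)^{-1}$. The Ward identity $\sum_u|G_{tu}|^2=\operatorname{Im}G_{tt}/\eta$ gives
$$\frac1n\sum_u|G_{tu}|^\sigma\le\Big(\frac{|G_{tt}|}{n\eta}\Big)^{\sigma/2},\qquad0<\sigma\le2.\tag{2.2}$$

When one row $x=x_j$ is singled out, we drop the index $j$. A prime then marks objects built from the other rows, and $\mathbb E'$ denotes expectation over $x$. Put
$$A=I+G',\qquad Q=Q(z)=x^\top Ax.$$
The Sherman–Morrison formula gives
$$G=G'-\frac{G'xx^\top G'}{Q},\qquad y_t\,Gy=\frac{x_t\,G'x}{Q},\qquad\sum_t|G_{tt}-G'_{tt}|\le\frac2\eta.\tag{2.3}$$
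Let $\mu_j=\sum_ku_k(j)^2\delta_{\lambda_k}$ and $\tilde\mu_j(d\lambda)=\lambda\,\mu_j(d\lambda)$. Both are probability measures, and
$$\int\frac{\tilde\mu_j(d\lambda)}{\lambda-z}=y^\top Gy=1-\frac{\|x\|^2}{Q(z)}.\tag{2.4}$$

For $k\in\mathbb N$ and a fixed index $t$, define
$$Q_k=Q-\frac{k\,(G'x)_t^2}{1+kG'_{tt}},\qquad Q_\infty=Q-\frac{(G'x)_t^2}{G'_{tt}}.$$
These are quadratic forms in $x$ whose matrices differ from $A$ by rank one. Their $(t,t)$ entries are $(1+(k+1)G'_{tt})/(1+kG'_{tt})$ and $1$, respectively. By (2.3),
$$\frac{1+kG_{tt}}{1+kG'_{tt}}=\frac{Q_k}{Q},\qquad\frac{G_{tt}}{G'_{tt}}=\frac{Q_\infty}{Q}.\tag{2.5}$$

### 2.2 Quadratic forms in a heavy-tailed row

**Lemma 2.1.** *(a) Let $q>\alpha$ and $M\in(0,\infty]$. Then $n\mathbb E[v_t^q;v_t\le M]\lesssim M^{q-\alpha}$. If $q-2a<\alpha$ and $b\ge0$, then*
$$n\,\mathbb E\big[v_t^q(1+bv_t^2)^{-a};\,v_t\le M\big]\lesssim(b+M^{-2})^{(\alpha-q)/2}.$$
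*(b) If $\alpha<\sigma\le1$ and $D\succeq0$, then $\mathbb E\min(1,x^\top Dx)\lesssim\big(n^{-1}\sum_tD_{tt}^{\sigma/2}\big)^{\alpha/\sigma}$.*

Call a complex symmetric $n\times n$ matrix $G$ *regular* if at least $n/2$ indices $t$ have the following property: $|G_{tt}|\le1/4$, and $|G_{tu}|>1/100$ for at most $n/100$ indices $u\ne t$.

**Lemma 2.2.** *Let $G$ be deterministic and regular.*

*(a) Let $A_1,\dots,A_l$ be symmetric matrices that differ from $I+G$ by rank at most one. Let $\nu_i\ge0$ with $\nu=\sum_i\nu_i\in(0,1)$, and let $0\le a<\min(\nu,1/2)$ and $q\ge0$. Then, for all $t,u$,*
$$\mathbb E\Big[(1+|\zeta_t|+|\zeta_u|)^q\prod_i|x^\top A_ix|^{-\nu_i}\,\Big|\,v_t,v_u\Big]\lesssim\prod_i\big(1+v_t^2|(A_i)_{tt}|+v_u^2|(A_i)_{uu}|\big)^{-a\nu_i/\nu}.$$

*(b) If $\operatorname{Im}G\succeq0$, $D\succeq0$ and $\xi\ge0$, then*
$$\big|\mathbb E\exp\big(i\xi x^\top(I+G)x-x^\top Dx\big)\big|\lesssim(1+\xi)^{-2}.$$

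**Lemma 2.3.** *Let $\alpha\in(0,2)$ and fix $z\in\mathbb C^+$. Every subsequence has a further subsequence along which $n^{-1}\sum_t\delta_{G_{tt}(z)}$ converges in probability to the deterministic law of some variable $g$. Along it, the conditional laws of $(\|x\|^2,Q)$ and of $(\|x\|^2-x_t^2,Q_\infty-x_t^2)$, given the other rows, converge in probability to the law of a pair $(\Sigma,S)$ with*
$$\mathbb Ee^{-\kappa\Sigma+i\xi S}=\exp\big(-\Gamma(1-\beta)\,\mathbb E(\kappa-i\xi(1+g))^\beta\big),\qquad\kappa,\xi\ge0.$$

### 2.3 The one-row inequality

Let $\alpha\in(0,1)$. Fix $a$ with $\beta<a<\min(\alpha,1/2)$ and an integer $K>2\alpha/(a-\beta)$. Put
$$\delta=\frac{\alpha(1-\alpha)}{100},\qquad L=n^{\alpha\delta/10},\qquad\sigma=\alpha+2\theta,\qquad s_k=(\sigma-\beta)\frac{K+1-k}{K}.$$
Here $\theta>0$ is sufficiently small in terms of $\alpha$, $a$ and $K$. In particular, $\sigma\le(1+\alpha)/2$. Define
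$$\omega(g)=1+\sum_{k=1}^K\big(|1+kg|+L^{-2}\big)^{-s_k},\qquad U=\frac1n\sum_t\omega(G_{tt})\,|G_{tt}|^\sigma.$$
The weight $\omega(g)$ can only be large when $|g|>1/(2K)$. Hence
$$1\le\omega\lesssim L^{2s_1}=L^{\alpha+4\theta},\qquad\frac1n\sum_t\omega(G_{tt})\lesssim1+U.\tag{2.6}$$

For a singled-out row put
$$c_{tu}=\frac{x_tx_u}{Q}\quad\text{if }v_t\le L,\qquad\qquad c_{tu}=\frac{(Ax)_t\,x_u}{Q}-\mathbf 1_{\{t=u\}}\quad\text{if }v_t>L.$$
By (2.3), the vector $\sum_uc_{tu}G'e_u$ equals $y_tGy$ in the first case and $y_tGy-Ge_t$ in the second. Let $N_t=\#\{j:v_{jt}>L\}$, and let the superscript $(j)$ refer to the removal of row $j$. Since $zGe_t=-e_t+\sum_jy_{jt}Gy_j$, we obtain
$$(z-N_t)\,Ge_t=-e_t+\sum_j\sum_uc^{(j)}_{tu}\,G^{(j)}e_u.\tag{2.7}$$

**Lemma 2.4.** *Let $n^{\delta-1}/2\le\eta\le1$ and $U'\le1/20$. Then $G'$ is regular, and*
$$\mathbb E'\Big[\omega(G_{tt})|c_{tu}|^\sigma;\ \max_sv_s\le n^{11/\alpha}\Big]\lesssim\begin{cases}n^{-1}\omega(G'_{tt}),&t=u,\\ n^{-2}\omega(G'_{tt})\,\omega(G'_{uu}),&t\ne u.\end{cases}$$
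*The implied constant depends only on the law of $X_{11}$.*

## 3. Main results

### 3.1 The limiting density

Let $\Theta_0\sim\mathrm{Beta}(1-\beta,\beta)$ and $\Theta_1\sim\mathrm{Beta}(1-\beta,1+\beta)$, and put
$$\Psi(\xi)=\mathbb E\frac{1-e^{-i\xi\Theta_0}}{\Theta_0},\qquad\phi(\xi)=\mathbb Ee^{-i\xi\Theta_1}.$$

**Theorem 3.1.** *Let $\alpha\in(0,2)$ and $\gamma\in(0,\infty)$. On $(0,\infty)$ the law $H_{\alpha,\gamma}$ has a continuous and strictly positive density $\rho$. In particular, its support is $[0,\infty)$. Moreover,*
$$\rho(E)=\frac1{\pi\gamma}\operatorname{Re}\int_0^\infty e^{i\xi E-\tau(E)\Psi(\xi)}\,d\xi,\tag{3.1}$$
*where $\tau$ is continuous and solves, at $z=E$,*
$$\frac\gamma\tau=1+i\beta\int_0^\infty\phi(\xi)\,e^{i\xi z-\tau\Psi(\xi)}\,d\xi.\tag{3.2}$$

### 3.2 Poisson statistics and localization

In this subsection (A) holds with $\alpha\in(0,1)$. We put $E_0=C_0(1+\gamma)^{1/\alpha}$, where $C_0$ is a sufficiently large constant depending only on the law of $X_{11}$. By Theorem 3.1, a positive fraction of the eigenvalues lies above $E_0$.

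**Theorem 3.2 (Poisson statistics).** *For every compact interval $I\subset(E_0,\infty)$ and every nonnegative $\psi\in C^1_c(\mathbb R)$,*
$$\int_I\bigg|\,\mathbb E\exp\Big(-\sum_k\psi\big(p(\lambda_k-E)\big)\Big)-\exp\Big(-\rho(E)\int(1-e^{-\psi(t)})\,dt\Big)\bigg|\,dE\to0.$$

Thus every subsequence has a further subsequence along which $\Xi_{n,E}$ converges to a Poisson process of intensity $\rho(E)$ for almost every $E>E_0$. If $E$ is independent of the data and has any density on $(E_0,\infty)$, then $\sum_k\delta_{p\rho(E)(\lambda_k-E)}$ converges to a Poisson process of intensity one.

**Theorem 3.3 (Complete localization).** *We have*
$$\lim_{\varepsilon\downarrow0}\ \limsup_{n\to\infty}\ \frac1p\,\mathbb E\sum_{k:\lambda_k>E_0}\ \sum_{j=1}^pu_k(j)^2\,\mathbf 1_{\{u_k(j)^2<\varepsilon\}}=0.$$

At most $1/\varepsilon$ coordinates of a unit vector have square at least $\varepsilon$. So, apart from an arbitrarily small fraction, the eigenvectors above $E_0$ carry almost all their mass on a number of coordinates that does not grow with $n$.

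Both theorems rest on the following estimate.

**Theorem 3.4.** *Let $G$ be the resolvent of $B_m=\sum_{j\le m}y_jy_j^\top$. Uniformly in $m\le p$, $t\le n$, $E\ge E_0$ and $n^{\delta-1}/2\le\eta\le1$,*
$$\mathbb E\sum_{u=1}^n|G_{tu}(E+i\eta)|^\sigma\lesssim1\qquad\text{and}\qquad\mathbb P(U>1/40)\lesssim n^{-10}.$$

## 4. Discussion

In the proportional regime, $\operatorname{tr}(\mathbf R^2)$ is asymptotically Gaussian [10]. Theorem 3.2 shows that linear spectral statistics of the same matrix converge to Poisson integrals on the scale of the eigenvalue spacing. Theorem 3.3 shows that pure noise produces a positive fraction of sparse principal components. For such data, sparse loadings are therefore not in themselves evidence of dependence.

The condition $\alpha<1$ is needed because the exponent $\sigma$ must exceed $\alpha$ for the small entries of a row to be summable, and must stay below $1$ for resonances to be integrable. This is also the threshold predicted for Lévy matrices [19].

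Our results have three limitations. First, we do not determine the smallest possible $E_0$ or the local statistics below it. Second, Theorem 3.2 is not proved at each individual $E$; we average over $E$ to discard rows of very large norm and to count nearby eigenvalues. Third, the Gaussian factor in (A) is used for anti-concentration, so Theorems 3.2–3.4 do not cover all regularly varying laws.

## 5. Proofs of the main theorems

### 5.1 Proof of Theorem 3.1

As $H_{\alpha,\gamma}$ depends only on $\alpha$ and $\gamma$, we may assume (A). By Montel's theorem, $\mathbb E(1+G_{11}(z))^\beta$ converges along a subsequence to an analytic function $m(z)$ on $\mathbb C^+$. Fix $z$ and pass to a further subsequence as in Lemma 2.3.

Put $w_t=-1/G_{tt}$. The Schur complement formula gives $|w_t-z|\le B_{tt}+(B^2)_{tt}/\eta$. Since $\mathbb Ee^{yy^\top}=(1+(e-1)/n)I$, the Golden–Thompson inequality gives $\mathbb E\operatorname{tr}e^B\lesssim n$. Hence $w_t$ has bounded moments and converges in law to $w=-1/g$, with $\operatorname{Im}w\ge\eta$. Moreover $m=\mathbb E(1+g)^\beta$, so $\tau=\gamma/m$ lies in the sector
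$$\mathcal S=\{\tau\ne0:-\pi\beta\le\arg\tau\le0\}.$$

**Step 1: The law of $w$.** Single out a row and write $h=x_t$, $\varphi=G'e_t/G'_{tt}$ and $x^\top\varphi=h+b$. Neither $b$ nor $Q_\infty-h^2$ depends on $h$. From (2.3), (2.5) and $zG_{tt}=-1+\sum_jy_{jt}(Gy_j)_t$ we get
$$w_t=w'_t-\frac{(h+b)^2}{Q_\infty},\qquad z-w_t=\sum_j\Big(\frac{h(h+b)}{Q_\infty}\Big)^{(j)}.$$
Therefore, for $\xi\ge0$,
$$\mathbb E\big[(z-w_t)e^{i\xi w_t}\big]=p\,\mathbb E\big[h(h+b)\,Q_\infty^{-1}e^{i\xi w_t}\big].\tag{5.1}$$

The matrix of $Q_\infty-\|x\|^2$ is the resolvent of $B'$ with row and column $t$ deleted. Hence $\operatorname{Im}(zQ_\infty)\ge\eta\|x\|^2$. Also $\|\varphi\|^2=\operatorname{Im}w_t'/\eta$, and sign symmetry gives
$$n\,\mathbb E'\big[y_t^2|b|^2/\|x\|^2\big]\lesssim\|\varphi\|^2/n.\tag{5.2}$$
Replacing $h$ by $-h$ changes $e^{i\xi w_t}$ by at most $4\xi|hb/Q_\infty|$. So by (5.2), the term containing $hb$ in (5.1) tends to zero.

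The remaining term is the expectation of a bounded function under the probability measure $ny_t^2\,d\mathbb P$. Under this measure $b/\|x\|\to0$, again by (5.2). The event $h^2\notin[\epsilon,1/\epsilon]$ has measure $O(\epsilon^{1-\beta}+\epsilon^\beta)$, because $(\|x\|^2-h^2)^{-1}$ has bounded mean (see (6.1)). By Lemma 2.3, the right-hand side of (5.1) therefore converges to
$$\gamma\,\mathbb E[e^{i\xi w}]\ \mathbb E\int_0^\infty\frac{u}{u+S}\exp\Big(\frac{-i\xi u}{u+S}\Big)\,\beta u^{-\beta-1}du.$$

For entire $f$ with $f(0)=0$ and $S\notin(-\infty,0]$,
$$\int_0^\infty f\Big(\frac u{u+S}\Big)u^{-\beta-1}du=S^{-\beta}\,\Gamma(\beta)\Gamma(1-\beta)\,\mathbb E\frac{f(\Theta_0)}{\Theta_0}.\tag{5.3}$$
This follows by substitution for $S>0$, and in general by analytic continuation. From $(-iS)^{-\beta}=\Gamma(\beta)^{-1}\int_0^\infty\xi^{\beta-1}e^{i\xi S}d\xi$ and Lemma 2.3, we get $\mathbb ES^{-\beta}=(\beta\Gamma(\beta)\Gamma(1-\beta)m)^{-1}$. Thus
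$$\mathbb E[(z-w)e^{i\xi w}]=\tau\,\mathbb E[e^{i\xi w}]\,\mathbb Ee^{-i\xi\Theta_0}.$$
Solving this differential equation in $\xi$ gives
$$\mathbb Ee^{i\xi w}=e^{i\xi z-\tau\Psi(\xi)},\qquad\xi\ge0.\tag{5.4}$$
Euler's integral gives $(1-1/w)^\beta=1-\beta\,\mathbb E_{\Theta_1}(w-\Theta_1)^{-1}$, so (5.4) implies (3.2). It also implies
$$\gamma\int\frac{H_{\alpha,\gamma}(d\lambda)}{\lambda-z}+\frac{\gamma-1}z=\mathbb Eg=i\int_0^\infty e^{i\xi z-\tau\Psi(\xi)}d\xi.\tag{5.5}$$

**Step 2: Boundary values.** We follow the approach of Belinschi, Dembo and Guionnet [5]. We have $\Psi(\xi)=(i\xi)^\beta/\Gamma(1+\beta)+O(1)$, so
$$\operatorname{Re}(\tau\Psi(\xi))\ge|\tau|(c\xi^\beta-C),\qquad\tau\in\mathcal S.\tag{5.6}$$

Let $z\to E>0$. Suppose that $\tau\to\infty$ along some sequence. Then $m\to0$, and hence $\mathbb E|1+g|^\beta\to0$, since $(1+g)^\beta$ lies in a sector of opening $\pi\beta<\pi$. Thus $w\to1$ in probability. This contradicts (5.4) and (5.6) for a large fixed $\xi$.

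If $|\tau|\le1$, we integrate $e^{i\xi z}$ by parts in (3.2). We have $|\Psi'|\le1$, $|\phi(\xi)|\lesssim(1+\xi)^{\beta-1}$ and $\phi'\in L^1$. Together with (5.6), this shows that the integral in (3.2) is $O(1/|z|)$. So $\tau$ also stays away from $0$.

The cluster set of $\tau(z)$ at $E$ is therefore a compact connected subset of $\mathcal S$. It consists of solutions of (3.2) with $z=E$. Both sides of that equation are analytic in the half-plane $\operatorname{Re}(i^\beta\tau)>0$, which contains $\mathcal S$. They are not identical, as is seen by letting $\tau\downarrow0$. The solutions are thus isolated, and the cluster set is a single point.

Hence $\tau$ extends continuously to $(0,\infty)$. Stieltjes inversion in (5.5) gives the continuous density (3.1).

**Step 3: Positivity.** Write $\tau(E)=|\tau|e^{-i\beta\vartheta}$ with $\vartheta\in[0,\pi]$, and put $c(u)=u/(u+e^{i\vartheta})$. By (5.3), and by continuity at $\vartheta=\pi$, the function $\tau\Psi(\xi)$ is a positive multiple of $\int_0^\infty(1-e^{-i\xi c(u)})u^{-\beta-1}du$.

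For $\xi\ge0$, the number $e^{-i\xi c(u)}$ equals $\mathbb Ee^{-i\xi J}$, where $J$ is Cauchy with center $\operatorname{Re}c(u)$ and scale $|\operatorname{Im}c(u)|$. So $e^{-\tau\Psi(\xi)}=\mathbb Ee^{-i\xi Z}$ for a driftless infinitely divisible variable $Z$, and $\gamma\rho(E)$ is the density of $Z$ at $E$.

If $\vartheta=0$, the support of $Z$ is $[0,\infty)$. If $\vartheta>0$, there are jumps of both signs, including arbitrarily small ones, and the support is $\mathbb R$. Sharpe [17] proved that if all positive powers of the modulus of an infinitely divisible characteristic function are integrable, then the zero set of the continuous density is empty or a closed half-line. This applies by (5.6), and gives $\rho(E)>0$. ∎

### 5.2 Proof of Theorem 3.4

Let $N_0=\lceil120/(\alpha^2\delta)\rceil$. Let $\mathcal E_m$ be the event that, for the first $m$ rows, all $v_{jt}\le n^{11/\alpha}$ and all $N_t\le N_0$. By (2.1), $\mathbb P(\mathcal E_m^c)\lesssim n^{-10}$. This event is inherited when a row is removed. On it we have $|z-N_t|\ge E/2$, provided $E_0\ge2N_0$.

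Below, $\Lambda=C(1+\gamma)E^{-\sigma}$, where $C$ depends only on the law of $X_{11}$. We choose $C_0$ so large that $\Lambda\le1/640$.

**Step 1: The bound on $U$.** The argument is in the spirit of Stein's method for concentration [7]. The function $\omega(g)|g|^\sigma$ is $\sigma$-Hölder with constant $O(L^4)$. By (2.3), removing a row changes $U$ by $O(L^4(n\eta)^{-\sigma})$, which is at most $d:=n^{-\alpha\delta/2}$.

Taking the $t$-th coordinate in (2.7), we get on $\mathcal E_m$
$$U\lesssim E^{-\sigma}\Big(\frac1n\sum_t\omega(G_{tt})+\sum_{j\le m}W_j\Big),\qquad W_j=\frac1n\sum_{t,u}\omega(G_{tt})\,|c^{(j)}_{tu}|^\sigma|G^{(j)}_{tu}|^\sigma.$$
If $U^{(j)}\le1/20$, then Lemma 2.4, (2.2) and (2.6) give
$$\mathbb E'\big[W_j;\ \max_sv_{js}\le n^{11/\alpha}\big]\lesssim n^{-1}\big(U^{(j)}+L^{4s_1}(n\eta)^{-\sigma/2}\big)\lesssim n^{-1}.$$
Here we used $n\eta\ge L^{10}/2$ and $s_1<\sigma$.

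For $l\le\log^2n+1$, the intervals $J_l=[\frac1{80}-ld,\frac1{40}+ld]$ lie in $[\frac1{160},\frac1{20}]$. Put $P_m(l)=\mathbb P(\mathcal E_m,\ U(B_m)\in J_l)$. If $U\in J_l$, then $U^{(j)}\in J_{l+1}$ for all $j$. Taking expectations on this event, and using (2.6), yields
$$\tfrac1{160}P_m(l)\le\Lambda\big(P_m(l)+P_{m-1}(l+1)\big).$$
Hence $P_m(l)\le\frac13P_{m-1}(l+1)$. Since $U(B_0)=\omega(-1/z)|z|^{-\sigma}<1/160$, we have $P_0(l)=0$. Iterating gives $P_m(0)\le3^{-\lfloor\log^2n\rfloor}$.

The sequence $U(B_0),U(B_1),\dots$ has steps of size at most $d$, so it cannot exceed $1/40$ without visiting $J_0$. Therefore
$$\mathbb P\big(\mathcal E_m,\ U(B_m)>1/40\big)\le p\,3^{-\lfloor\log^2n\rfloor}.\tag{5.7}$$

**Step 2: The fractional moment.** Let $Z_m=n^{-1}\sum_t\omega(G_{tt})\|Ge_t\|_\sigma^\sigma$. It is deterministically at most $n^3$. By (2.7), on $\mathcal E_m$,
$$\|Ge_t\|_\sigma^\sigma\lesssim E^{-\sigma}\Big(1+\sum_{j,u}|c^{(j)}_{tu}|^\sigma\,\|G^{(j)}e_u\|_\sigma^\sigma\Big).$$
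If $U\le1/40$, then $U^{(j)}\le1/20$ for every $j$. Lemma 2.4, (2.6) and (5.7) now give
$$\mathbb E[Z_m;\mathcal E_m]\le\Lambda+\Lambda\,\mathbb E[Z_{m-1};\mathcal E_{m-1}]+o(1),$$
uniformly in $m$. Since $Z_0\lesssim1$ and $\mathbb E[Z_m;\mathcal E_m^c]\lesssim n^{-7}$, it follows that $\mathbb EZ_m\lesssim1$. The columns are exchangeable and $\omega\ge1$, so the theorem follows. ∎

### 5.3 Passing to the real axis

Fix a compact interval $I\subset(E_0,\infty)$ and $\ell>0$, and single out the last row. For $E\in I$ put
$$\eta=n^{\delta-1},\qquad\eta_1=n^{-1-6\delta},\qquad z=E+i\eta,\qquad W=[E-\ell/p,\,E+\ell/p].$$
Let $P$ be the spectral projection of $B'$ onto $[E-\eta,E+\eta]$, and let $T=G'(z)^*G'(z)\succeq0$. Call $z'$ *admissible* if $\operatorname{Im}z'\ge0$, $|z'-E|\le\eta/2$ and $\operatorname{dist}(z',\operatorname{spec}B')\ge\eta_1$.

**Lemma 5.1.** *There are events $\mathcal A_E$, determined by $B'$, with $\int_I\mathbb P(\mathcal A_E^c)\,dE\lesssim n^{-3\delta}$, on which the following statements hold.*

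*(a) $\operatorname{rank}P\le n^{5\delta}$.*

*(b) $n^{-1}\sum_t(n^\delta P_{tt}/\eta_1^2)^{\sigma/2}\lesssim n^{-\delta}$.*

*(c) $G'(z)$ is regular, and so is $G'(z')$ for every admissible $z'$. Moreover $|Q(z')-Q(z)|\le x^\top\Delta x$ for all such $z'$, where $\Delta\succeq0$ depends only on $B'$ and $n^{-1}\sum_t\Delta_{tt}^{\sigma/2}\lesssim n^{-\sigma/3}$.*

*Proof.* Fix an integer $k$ with $2k\delta\ge1+2/\sigma$, and let $\Pi=(\eta^2T)^k$. Then $P\preceq2^k\Pi$.

By partial fractions, $\Pi$ is a linear combination of the matrices $\eta^lG'(z)^l$, $1\le l\le k$, and their conjugates. The matrix $G'(z)^l$ is a multiple of the $(l-1)$-th derivative of $G'$. By Cauchy's estimate and the subharmonicity of $|G'_{tu}|^\sigma$, the quantity $|\Pi_{tu}|^\sigma$ is at most $C\eta^\sigma$ times the average of $|G'_{tu}|^\sigma$ over the disc of radius $\eta/2$ around $z$. Theorem 3.4 thus gives $\mathbb E\sum_{t,u}|\Pi_{tu}|^\sigma\lesssim n\eta^\sigma$.

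Let $r$ be the number of eigenvalues of $B'$ within distance $n^\delta\eta$ of $E$. Then $\int_Ir\,dE\le2n^{2\delta}$. Define $\mathcal A_E$ by the conditions
$$U'\le\tfrac1{40},\qquad\frac1n\sum_{t,u}|G'_{tu}(z)|^\sigma\le n^{3\delta},\qquad r\le n^{5\delta},\qquad\sum_{t,u}|\Pi_{tu}|^\sigma\le n^{1-\sigma+4\delta}.$$
The probability bound follows from Markov's inequality and Theorem 3.4. Statement (a) is immediate.

For (b), let $F$ be diagonal, with $F_{tt}=\Pi_{tt}^{\sigma/4-1/2}$ if $\Pi_{tt}\ge n^{-2/\sigma}$ and $F_{tt}=0$ otherwise. Since $\Pi_{tu}^2\le\Pi_{tt}\Pi_{uu}$, the squared Frobenius norm of $F\Pi F$ is at most $\sum_{t,u}|\Pi_{tu}|^\sigma$.

Now $\Pi=\Pi_1+\Pi_2$, where $\Pi_1,\Pi_2\succeq0$, $\operatorname{rank}\Pi_1\le r$ and $\|\Pi_2\|\le n^{-2k\delta}$. Thus $\operatorname{tr}F\Pi_2F\le1$, while $\operatorname{tr}F\Pi_1F$ is at most $\sqrt r$ times the Frobenius norm of $F\Pi F$. Consequently
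$$\sum_t\Pi_{tt}^{\sigma/2}\le2+\Big(r\sum_{t,u}|\Pi_{tu}|^\sigma\Big)^{1/2}\lesssim n^{(1-\sigma)/2+5\delta}.$$
The left-hand side of (b) is therefore $O(n^{-(1-\sigma)/2+12\delta})$, and $(1-\sigma)/2\ge25\delta$.

For (c), note that for admissible $z'$ and every eigenvalue $\lambda$ of $B'$,
$$\Big|\frac1{\lambda-z'}-\frac1{\lambda-z}\Big|\lesssim\frac{\eta^2}{\eta_1|\lambda-z|^2}.$$
So $\Delta=C\eta^2\eta_1^{-1}T$ satisfies $|Q(z')-Q(z)|\le x^\top\Delta x$ and $|G'_{tu}(z')-G'_{tu}(z)|\le(\Delta_{tt}\Delta_{uu})^{1/2}$. Also
$$\frac1n\sum_t\Delta_{tt}^{\sigma/2}\lesssim n^{(8\delta-1)\sigma/2+3\delta}\le n^{-\sigma/3}.$$
Hence $\Delta_{tt}\le1/200$ for all but $o(n)$ indices. Regularity now follows from (6.2) below. ∎

Next we cut off rows of large norm. For $\kappa\in(0,1)$ put
$$\chi=\frac{e^{-\kappa\|x\|^2}-e^{-2\kappa\|x\|^2}}{\kappa\|x\|^2}\in(0,1),\qquad e(\kappa)=\limsup_n\mathbb E(1-\chi).$$
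Since $\|x\|^2$ is tight, $e(\kappa)\to0$ as $\kappa\to0$. For $D\succeq0$ determined by $B'$, define
$$\varrho_D(z')=\frac1\pi\operatorname{Re}\int_0^\infty\mathbb E'\big[\|x\|^2\chi\,e^{-x^\top Dx+i\xi Q(z')}\big]\,d\xi.$$
If $\operatorname{Im}z'>0$, then by (2.4) this is the Poisson integral at $z'$ of the measure $\mathbb E'[\chi e^{-x^\top Dx}\tilde\mu_p]$.

If $G'(z')$ is regular, Lemma 2.2(b) bounds the integrand by $C\kappa^{-1}(1+\xi)^{-2}$. Since also $\|x\|^2\chi\le\kappa^{-1}$, we get in that case
$$\varrho_D\lesssim\kappa^{-1}\big(\mathbb E'e^{-x^\top Dx}\big)^{1/2},\qquad|\varrho_0-\varrho_D|\lesssim\kappa^{-1}\big(\mathbb E'\min(1,x^\top Dx)\big)^{1/2}.\tag{5.8}$$

Let $f:\mathbb R\to[0,1]$ be a continuous function determined by $B'$. We require that it vanish within distance $\eta_1$ of $\operatorname{spec}B'$ and equal one at distance at least $2\eta_1$. Let $\varphi$ be continuous, supported in $W$ and determined by $B'$. Letting $\operatorname{Im}z'\downarrow0$ and using dominated convergence, we obtain on $\mathcal A_E$
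$$\mathbb E'\Big[\chi e^{-x^\top Dx}\int\varphi f\,d\tilde\mu_p\Big]=\int\varphi(\lambda)f(\lambda)\varrho_D(\lambda)\,d\lambda.\tag{5.9}$$

We call an error term *negligible* if the $\limsup$ of its $L^1(I,dE)$ norm, as $n\to\infty$, is $O(e(\kappa))$.

**Lemma 5.2.** *(a) Uniformly over random functions $\Phi$ that are supported in $W$ and bounded by a constant,*
$$p\,\mathbb E\int\Phi\,d\mu_p=\frac pE\,\mathbb E\Big[\mathbf 1_{\mathcal A_E}\,\chi\int\Phi f\,d\tilde\mu_p\Big]+\text{negligible}.$$

*(b) The quantity $\mathbb E\big[\mathbf 1_{\mathcal A_E}\sup_\lambda|\varrho_0(\lambda)-E\rho(E)|\big]$ is negligible. The supremum runs over admissible $\lambda\in W$.*

*Proof.* (a) The cost of inserting $\chi$ is controlled by
$$\int_Ip\,\mathbb E[(1-\chi)\mu_p(W)]\,dE\le2\ell\,\mathbb E(1-\chi).$$
On $W$, the measures $\mu_p$ and $\tilde\mu_p/E$ agree up to a factor $1+O(1/n)$.

Next, $\mathbb E'[\chi\tilde\mu_p(W)]\lesssim\eta\varrho_0(z)\lesssim\eta/\kappa$, unless $G'(z)$ fails to be regular. This failure has probability $O(n^{-10})$. So $\mathcal A_E^c$ contributes $O(\kappa^{-1}n^\delta n^{-3\delta})$ after integration over $E$.

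On $\mathcal A_E$, the set $W\cap\{f<1\}$ is covered by at most $n^{5\delta}$ intervals $[\lambda'-2\eta_1,\lambda'+2\eta_1]$ with $\lambda'\in\operatorname{spec}B'$. Each point $\lambda'+i\eta_1$ is admissible, so each interval has $\mathbb E'[\chi\tilde\mu_p]$-mass $O(\eta_1/\kappa)$. The total contribution is $O(\kappa^{-1}n^{-\delta})$.

(b) Fix $\eta_2\in(0,1)$ and put $z_2=E+i\eta_2$. On $\mathcal A_E$ we have
$$|Q(\lambda)-Q(z_2)|\le x^\top(\Delta+\eta_2T)x.$$
The matrix $G'(z_2)$ is regular with probability tending to one. When it is, the bound $C\kappa^{-1}(1+\xi)^{-2}$ on the integrands gives
$$|\varrho_0(\lambda)-\varrho_0(z_2)|\lesssim\kappa^{-1}\big(\mathbb E'\min(1,x^\top(\Delta+\eta_2T)x)\big)^{1/3}.$$
By Lemma 2.1(b) and Theorem 3.4, the expectation of the right-hand side over $\mathcal A_E$ tends to zero as $n\to\infty$ and then $\eta_2\to0$.

We have $\varrho_0(z_2)\le1/(\pi\eta_2)$. By Lemma 2.3 and the same domination, $\varrho_0(z_2)-\mathbb E\varrho_0(z_2)\to0$ in $L^1$.

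Finally, $\mathbb E\varrho_0(z_2)$ is the Poisson integral of $\mathbb E[\chi\tilde\mu_p]$. In $L^1(dE)$ it is within $\mathbb E(1-\chi)$ of the Poisson integral of $\mathbb E\tilde\mu_p$. The latter converges to the Poisson integral of $\lambda H_{\alpha,\gamma}(d\lambda)$, by [11]. By Theorem 3.1, this tends to $E\rho(E)$ uniformly on $I$ as $\eta_2\to0$. ∎

### 5.4 Proof of Theorem 3.2

Choose $\ell$ with $\operatorname{supp}\psi\subset[-\ell,\ell]$. Put $\psi_E(\lambda)=\psi(p(\lambda-E))$, and let $X$ and $X'$ be the sums of $\psi_E$ over the eigenvalues of $B$ and $B'$, respectively. Let $F_n(s)=\mathbb Ee^{-sX}$ for $0\le s\le1$. Since $\sum_j\mu_j=\sum_k\delta_{\lambda_k}$ and the rows are exchangeable,
$$-F_n'(s)=p\,\mathbb E\Big[e^{-sX}\int\psi_E\,d\mu_p\Big].\tag{5.10}$$

**Step 1: The effect of one row on the spectrum.** Put $q(\lambda)=Q(\lambda)/\|x\|^2=1+y^\top G'(\lambda)y$. For almost every $\lambda$, the number of eigenvalues above $\lambda$ is larger for $B$ than for $B'$ by $\mathbf 1_{\{q(\lambda)<0\}}$. Hence
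$$X-X'=\int_W\psi_E'(\lambda)\,\mathbf 1_{\{q(\lambda)<0\}}\,d\lambda.\tag{5.11}$$
On $\mathcal A_E$, the inadmissible points of $W$ have Lebesgue measure $O(n^{-1-\delta})$. They contribute $O(n^{-\delta})$ to (5.11).

We use (5.11) twice. First, by Lemmas 5.1(c) and 2.1(b), the real numbers $Q(\lambda)$ for admissible $\lambda\in W$ are uniformly within $o(1)$ of $Q(z)$, in probability. By Lemma 2.2(a), $1/|Q(z)|$ is tight. With probability tending to one, all these numbers therefore have the same sign. So
$$\mathbb E\big[\mathbf 1_{\mathcal A_E}\min(1,|X-X'|)\big]\to0.\tag{5.12}$$

Second, suppose that $\mathcal A_E$ holds, that $y^\top Py\le\eta_1^2$, and that $\lambda_*\in W$ is an admissible eigenvalue of $B$. Then $q(\lambda_*)=0$. Write $q=q_1+q_2$, where $q_2=y^\top PG'y$. We have $|q_2|\le\eta_1$ at admissible points.

It follows that $|y^\top(I-P)G'(\lambda_*)y|\ge1/2$, and hence
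$$q_1'(\lambda_*)=\|(I-P)G'(\lambda_*)y\|^2\ge1/4.$$
The poles of $q_1$ are at distance at least $\eta$ from $E$, so $q_1'\ge1/16$ throughout $W$. Therefore $q(\lambda)$ has the sign of $\lambda-\lambda_*$ at every admissible $\lambda\in W$ with $|\lambda-\lambda_*|>32\eta_1$. By (5.11),
$$X=X'+\psi_E(\lambda_*)+O(n^{-\delta}).\tag{5.13}$$

**Step 2: The Mecke equation.** Apply Lemma 5.2(a) to (5.10). With $D=n^\delta P/\eta_1^2$, we have
$$\mathbf 1_{\{y^\top Py>\eta_1^2\}}\lesssim e^{-n^\delta\|x\|^2}+\big(1-e^{-x^\top Dx}\big).$$
By (5.8), (5.9), Lemma 5.1(b) and Lemma 2.1(b), the event on the left contributes $o(1)$. On its complement we insert (5.13), and then apply (5.9) once more. This gives
$$-F_n'(s)=\frac pE\,\mathbb E\Big[\mathbf 1_{\mathcal A_E}e^{-sX'}\int\psi_Ee^{-s\psi_E}f\,\varrho_0\,d\lambda\Big]+\text{negligible}.$$
On $\mathcal A_E$ we have $f=1$ on $W$ outside a set of measure $o(1/n)$. Lemma 5.2(b) and (5.12) therefore yield
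$$-F_n'(s)=F_n(s)\,\rho(E)\int\psi(t)e^{-s\psi(t)}dt+r_n(s,E).$$
The remainder $r_n$ is negligible, uniformly in $s$, and does not depend on $\kappa$. Letting $\kappa\to0$ shows that $\int_0^1\int_I|r_n|\,dE\,ds\to0$.

Solving the differential equation with $F_n(0)=1$, we find
$$\Big|F_n(1)-\exp\Big(-\rho(E)\int(1-e^{-\psi})\Big)\Big|\le\int_0^1|r_n(s,E)|\,ds.$$
Integration over $E\in I$ completes the proof. ∎

### 5.5 Proof of Theorem 3.3

By Theorem 3.1, it suffices to treat the eigenvalues in a compact subset of the interior of an interval $I$ as above. Take $\psi\ge0$ with $\int\psi=1$. By exchangeability, the expression in the theorem is then at most
$$\int_Ip\,\mathbb E\sum_k\psi_E(\lambda_k)\,u_k(p)^2\,\mathbf 1_{\{u_k(p)^2<\varepsilon\}}\,dE.$$

By Lemma 5.2(a), we may restrict to $\mathcal A_E$ and to admissible $\lambda_k$, and insert $\chi$. Such an eigenvalue is simple by interlacing, and (2.4) gives
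$$\lambda_ku_k(p)^2=\frac{\|x\|^2}{\|G'(\lambda_k)x\|^2}.$$
Moreover, $G'(\lambda_k)^2\preceq C(T+P/\eta_1^2)$. So $u_k(p)^2<\varepsilon$ implies that $\|x\|^2<\sqrt\varepsilon$ or $x^\top Dx\ge1$, where $D=C'\sqrt\varepsilon\,(T+P/\eta_1^2)$.

By (5.8) and (5.9), the remaining contribution is at most a constant times
$$\kappa^{-1}\big(\mathbb Ee^{-\|x\|^2/\sqrt\varepsilon}\big)^{1/2}+\kappa^{-1}\sup_{E\in I}\big(\mathbb E[\mathbf 1_{\mathcal A_E}\min(1,x^\top Dx)]\big)^{1/2}.$$
By Lemmas 2.1(b) and 5.1(b) and Theorem 3.4, this vanishes as $n\to\infty$ and then $\varepsilon\to0$. Finally, let $\kappa\to0$. ∎

## 6. Proofs for Section 2

### 6.1 Proof of Lemma 2.1

Part (a) follows from (2.1) by summing over dyadic ranges of $v_t$. For (b), put $d=n^{-1}\sum_tD_{tt}^{\sigma/2}$. We have
$$\min(1,x^\top Dx)\le(x^\top Dx)^{\sigma/2}\le\sum_t|x_t|^\sigma D_{tt}^{\sigma/2}.$$
Splitting according to whether $\max_tv_t\le M$ gives the bound $C(M^{-\alpha}+M^{\sigma-\alpha}d)$. Choose $M=d^{-1/\sigma}$. ∎

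### 6.2 Proof of Lemma 2.2

Split the indices in the definition of regularity, other than $t$ and $u$, into four sets of size at least $n/9$. For $i=1,\dots,4$ in turn, let $t_i$ maximize $v_s$ among those $s$ in the $i$-th set that satisfy $|G_{st_l}|\le1/100$ for all $l<i$. There are always at least $n/13$ candidates.

Put $\mathfrak m=\min(1,v_{t_1},\dots,v_{t_4})$. It is independent of $(v_t,v_u)$, and
$$\mathbb P(\mathfrak m<y)\le4\,\mathbb P(v_1<y)^{n/13},\qquad y\le1.$$
For $y\ge Cn^{-1/\alpha}$ this is at most $4\exp(-cy^{-\alpha})$. For smaller $y$ we use $\mathbb P(v_1<y)\le\min(1-c,\,C'yn^{1/\alpha})$, which follows from $\mathbb EV^{-1}<\infty$. Thus
$$\mathbb E\mathfrak m^{-q}\lesssim1\qquad\text{for every }q>0.\tag{6.1}$$

The block of $G$ on $\{t_1,\dots,t_4\}$ has norm below $0.3$. Let $\mathsf V=\operatorname{diag}(v)$. By interlacing, for $\vartheta\in\{0,\pi/4\}$ the matrix $\operatorname{Re}(e^{i\vartheta}\mathsf V(I+G)\mathsf V)$ has four eigenvalues that are at least $0.4\mathfrak m^2$.

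(b) Given $v$, the modulus of the expectation is $|\det(I+M_1-iM_2)|^{-1/2}$, where $M_1\succeq0$ and $M_2=2\xi\operatorname{Re}\mathsf V(I+G)\mathsf V$. The function $s\mapsto\log|\det(I+sM_1-iM_2)|$ has derivative $\operatorname{tr}[M_1\operatorname{Re}(I+sM_1-iM_2)^{-1}]\ge0$. So the modulus is at most
$$|\det(I-iM_2)|^{-1/2}\lesssim(1+\xi\mathfrak m^2)^{-2}.$$
Now apply (6.1).

(a) The range of $a$ is open at its upper end. By Hölder's inequality it therefore suffices to treat $l=1$ and $q=0$.

Let $\mathfrak s_1\ge\mathfrak s_2$ be the two largest singular values of $M=\operatorname{Re}(e^{i\vartheta}\mathsf VA_1\mathsf V)$. This matrix differs from the one above by rank at most two, so $\mathfrak s_2\ge0.4\mathfrak m^2$. For one of the two values of $\vartheta$, we also have
$$\mathfrak s_1\ge\tfrac13\max\big(v_t^2|(A_1)_{tt}|,\,v_u^2|(A_1)_{uu}|\big).$$

We may increase $a$, so assume that $\nu-a<1/2$. Esseen's inequality $\mathbb P(|Z|\le r)\lesssim r\int_0^{1/r}|\mathbb Ee^{i\xi Z}|\,d\xi$ yields, given $v$,
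$$\mathbb E|\zeta^\top M\zeta|^{-\nu}\lesssim\int_0^\infty\xi^{\nu-1}(\xi\mathfrak s_1)^{-a}(1+\xi\mathfrak s_2)^{-1/2}d\xi\lesssim\mathfrak s_1^{-a}\mathfrak s_2^{a-\nu}.$$
Since $|x^\top A_1x|\ge|\zeta^\top M\zeta|$, the claim follows from (6.1). ∎

### 6.3 Proof of Lemma 2.3

By (2.3) and the Efron–Stein inequality, $n^{-1}\sum_tF(G_{tt})$ has variance $O(1/n)$ for every Lipschitz function $F$. The entries lie in a fixed disc, so the first claim follows by compactness. Perturbations of bounded rank and norm do not change the limit.

By sign symmetry,
$$\mathbb E'\Big|\sum_{s\ne u}G'_{su}y_sy_u\Big|^2\lesssim\frac1{n\eta^2},$$
and the same bound holds for the matrix of $Q_\infty$. So only the diagonal terms matter. For these, use independence together with
$$\mathbb Ee^{-bx_s^2}=1-n^{-1}\big(\Gamma(1-\beta)b^\beta+o(1)\big),$$
which holds locally uniformly in $\operatorname{Re}b>0$. This gives the formula for $\kappa>0$, and the case $\kappa=0$ follows by continuity. ∎

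### 6.4 Proof of Lemma 2.4

Since $\omega\ge1$ and $U'\le1/20$, Markov's inequality and the Ward identity give the following:
$$\text{at least }3n/4\text{ indices }t\text{ have }|G'_{tt}|\le\tfrac15\ \text{ and }\ \#\{u:|G'_{tu}|>\tfrac1{200}\}=o(n).\tag{6.2}$$
So $G'$ is regular.

If $|A_{ss}|<1/2$, then $|A_{ss}|\ge\operatorname{Im}G'_{ss}\ge\eta/4$. As $n^\theta\le L^{2s_1}$ for small $\theta$, we have for every $s$
$$|A_{ss}|^{-\theta}\lesssim\omega(G'_{ss}).\tag{6.3}$$
Write $d_k=|1+kG'_{tt}|$, so that $d_1=|A_{tt}|$.

**Step 1: $v_t\le L$, with the weight replaced by $1$.** We combine Lemmas 2.2(a) and 2.1(a). Since $a>\sigma-\beta=s_1$,
$$n\,\mathbb E'\big[|x_t^2/Q|^\sigma;\,v_t\le L\big]\lesssim(d_1+L^{-2})^{-s_1}\le\omega(G'_{tt}).$$
Since $a>2\theta$, for $u\ne t$,
$$n^2\,\mathbb E'|x_tx_u/Q|^\sigma\lesssim|A_{tt}|^{-\theta}|A_{uu}|^{-\theta}\lesssim\omega(G'_{tt})\,\omega(G'_{uu}).$$

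**Step 2: $v_t\le L$, the $k$-th term of the weight.** Outside the event $\Omega_k=\{|1+kG_{tt}|<1/2\}$ this term is bounded, and Step 1 applies.

Put $Q_*=Q$ if $d_1\ge1/2$, and $Q_*=Q_\infty$ otherwise. The $(t,t)$ entry of $Q_*$ has modulus at least $1/2$. By (2.5), $|Q_*|\le3|Q|$ on $\Omega_k$.

Put $s=s_k$ if $d_k>L^{-2}$, and $s=0$ otherwise. By (2.5),
$$\big(|1+kG_{tt}|+L^{-2}\big)^{-s_k}|Q|^{-\sigma}\lesssim(d_k+L^{-2})^{-s_k}\,|Q|^{s-\sigma}|Q_k|^{-s}.\tag{6.4}$$

*The case $u\ne t$.* On $\Omega_k$ we have $|Q|^{s-\sigma}\lesssim|Q|^{(s-\sigma)/2}|Q_*|^{(s-\sigma)/2}$, and $\sigma-s\ge\beta$. We apply Lemma 2.2(a) to the three forms $Q$, $Q_*$ and $Q_k$. The conditional expectation of $|x_tx_u|^\sigma|Q|^{s-\sigma}|Q_k|^{-s}\mathbf 1_{\Omega_k}$, given $v_t$ and $v_u$, is then at most a constant times
$$v_t^\sigma(1+v_t^2)^{-a\beta/(2\sigma)}\ v_u^\sigma(1+v_u^2|A_{uu}|)^{-a\beta/(2\sigma)}.$$
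As $a\beta/(2\sigma)>\theta$, Lemma 2.1(a) bounds its mean by $Cn^{-2}|A_{uu}|^{-\theta}$. Together with (6.3) and (6.4), this proves the required bound.

*The case $u=t$.* We replace $Q$ by $Q_*$ on the right of (6.4). The $(t,t)$ entry of $Q_k$ has modulus $b_k=d_{k+1}/d_k$. By Lemma 2.2(a), we must estimate
$$J=n\,\mathbb E\big[v_t^{2\sigma}(1+v_t^2)^{-a(1-s/\sigma)}(1+b_kv_t^2)^{-as/\sigma};\ v_t\le L\big].$$
If $s=0$ or $b_k\ge1$, then $J\lesssim1$, because $a>\sigma-\beta$.

Otherwise, sum over dyadic ranges of $v_t$. The range $v_t\le1$ contributes $O(1)$. For $1\le v_t^2\le1/b_k$, the terms behave like $v_t^{2\nu}$, where
$$\nu=\sigma-\beta-a+\frac{as_k}\sigma<s_k-\frac{\sigma-\beta}K=s_{k+1}.$$
The inequality follows from $a<\sigma$ and the choice of $K$. Beyond $v_t^2=1/b_k$, the terms decrease geometrically. In all cases,
$$J\lesssim1+(b_k+L^{-2})^{-s_{k+1}}.$$

Now $b_k\gtrsim\min(1,d_{k+1})$. Also $\max(d_k,d_{k+1})\gtrsim1$, because $(k+1)(1+kg)-k(1+(k+1)g)=1$. Hence
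$$(d_k+L^{-2})^{-s_k}J\lesssim1+(d_k+L^{-2})^{-s_k}+(d_{k+1}+L^{-2})^{-s_{k+1}}\lesssim\omega(G'_{tt}).$$
For $k=K$, the last inequality uses $s_{K+1}=0$.

**Step 3: $v_t>L$.** Here we use $\omega\lesssim L^{\alpha+4\theta}$ and $n\mathbb P(v_t>L)\lesssim L^{-\alpha}$. Write $h=x_t$ and
$$Q=A_{tt}h^2+2bh+S,$$
where $b$ and $S$ do not involve $h$. Then $(Ax)_t/Q$ is half the logarithmic derivative of $Q$ in $h$. It is therefore half a sum of at most two terms $1/(h-r)$ with $r\in\mathbb C$. Integrating over $\zeta_t$ alone, we get for every $\nu<1$
$$\mathbb E_{\zeta_t}|(Ax)_t/Q|^\nu\lesssim v_t^{-\nu},\qquad\mathbb E_{\zeta_t}|c_{tt}|^\nu\lesssim1.\tag{6.5}$$

*The case $u\ne t$.* By (6.5) and Lemma 2.1(a), the contribution is at most
$$Cn^{-2}L^{4\theta-\sigma}n^{22\theta/\alpha}.$$
This is $O(n^{-2})$ for small $\theta$.

*The case $u=t$.* The contribution is at most
$$Cn^{-1}L^{4\theta}\sup_{v>L}\mathbb E'\big[|c_{tt}|^\sigma\,\big|\,v_t=v\big].$$
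If $d_1\le1/L$, then $\omega(G'_{tt})\gtrsim L^{s_1}\ge L^{4\theta}$, and (6.5) suffices.

Let $d_1>1/L$, and put $M=L^{1/10}$. The event $\mathcal B=\{\max_{s\ne t}v_s\le M\}$ has probability $1-O(M^{-\alpha})$. By Lemma 2.1(a), (2.2) and $U'\le1/20$,
$$\mathbb E'[|S|^\sigma;\mathcal B]\lesssim M^{2\sigma},\qquad\mathbb E'[|b|^\sigma;\mathcal B]\lesssim M^{2\theta}\Big(\frac{|G'_{tt}|}{n\eta}\Big)^{\sigma/2}\lesssim M^{2\theta}\big(d_1L^{-4}\big)^\sigma.$$
The last step uses $|G'_{tt}|^{1/2}\lesssim Ld_1$ and $n\eta\ge L^{10}/2$.

Outside an event of conditional probability $O(L^{-\alpha/10})$, we therefore have
$$|h|\ge L^{9/10},\qquad|S|\le L^{2/5},\qquad|b|\le d_1.$$
In that case $|c_{tt}|=|bh+S|/|Q|\lesssim L^{-2/5}$.

On the exceptional event we use Hölder's inequality and (6.5) with $\nu=(3+\alpha)/4$. Altogether,
$$\mathbb E'\big[|c_{tt}|^\sigma\,\big|\,v_t\big]\lesssim L^{-c},$$
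where $c>0$ depends only on $\alpha$. Choosing $4\theta\le c$ completes the proof. ∎

## References

[1] Aggarwal, A., Bordenave, C. and Lopatto, P. (2022). Mobility edge for Lévy matrices. arXiv:2210.09458.

[2] Aggarwal, A., Lopatto, P. and Yau, H.-T. (2021). GOE statistics for Lévy matrices. *J. Eur. Math. Soc.* **23** 3707–3800.

[3] Aizenman, M. and Molchanov, S. (1993). Localization at large disorder and at extreme energies: an elementary derivation. *Comm. Math. Phys.* **157** 245–278.

[4] Auffinger, A., Ben Arous, G. and Péché, S. (2009). Poisson convergence for the largest eigenvalues of heavy tailed random matrices. *Ann. Inst. Henri Poincaré Probab. Stat.* **45** 589–610.

[5] Belinschi, S., Dembo, A. and Guionnet, A. (2009). Spectral measure of heavy tailed band and covariance random matrices. *Comm. Math. Phys.* **289** 1023–1055.

[6] Bordenave, C. and Guionnet, A. (2013). Localization and delocalization of eigenvectors for heavy-tailed random matrices. *Probab. Theory Related Fields* **157** 885–953.

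[7] Chatterjee, S. (2007). Stein's method for concentration inequalities. *Probab. Theory Related Fields* **138** 305–321.

[8] Cizeau, P. and Bouchaud, J.-P. (1994). Theory of Lévy matrices. *Phys. Rev. E* **50** 1810–1822.

[9] Dong, Z., Heiny, J. and Yao, J. (2026). Quadratic form of heavy-tailed self-normalized random vector with applications in $\alpha$-heavy Marčenko–Pastur law. arXiv:2603.07132.

[10] Heiny, J., Hu, X. and Seo, F. (2026). Non-Gaussian fluctuations for traces of squared sample correlation matrices in high dimensions. arXiv:2608.05871.

[11] Heiny, J. and Yao, J. (2022). Limiting distributions for eigenvalues of sample correlation matrices from heavy-tailed populations. *Ann. Statist.* **50** 3249–3280.

[12] Last, G. and Penrose, M. (2017). *Lectures on the Poisson Process*. Cambridge Univ. Press.

[13] Li, Y., Lin, Z., Liu, Y., Xie, J. and Zhao, H. (2026). Staircase phase transitions for the extreme eigenvalues of heavy-tailed sample correlation matrices. arXiv:2610.06731.

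[14] Li, Y., Pan, G., Xie, J. and Zhou, W. (2024). Necessary and sufficient condition for CLT of linear spectral statistics of sample correlation matrices. arXiv:2409.12536.

[15] Lin, Z., Pan, G., Zhao, H. and Zhou, W. (2026). Phase transition for the smallest eigenvalue of high-dimensional sample correlation matrices. arXiv:2609.15731.

[16] Minami, N. (1996). Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. *Comm. Math. Phys.* **177** 709–725.

[17] Sharpe, M. (1969). Zeroes of infinitely divisible densities. *Ann. Math. Statist.* **40** 1503–1505.

[18] Soshnikov, A. (2004). Poisson statistics for the largest eigenvalues of Wigner random matrices with heavy tails. *Electron. Commun. Probab.* **9** 82–91.

[19] Tarquini, E., Biroli, G. and Tarzia, M. (2016). Level statistics and localization transitions of Lévy matrices. *Phys. Rev. Lett.* **116** 010601.
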